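\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbf P}
\newcommand{\N}{\mathbb N}
\newcommand{\Mor}{\operatorname{Mor}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cH}{\mathcal H}

\title[Spaces of maps to hypersurfaces]{Unirationality of the spaces of maps to a hypersurface of small degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\it R\'esum\'e.}
Soit $X\subset\P^n$ une hypersurface lisse de degr\'e $d$ sur un corps alg\'ebriquement clos de caract\'eristique nulle. Lorsque $n$ d\'epasse un entier explicite ne d\'ependant que de $m$ et de $d$, on montre que, pour tout $e\ge1$, l'espace des morphismes de degr\'e $e$ de $\P^m$ dans $X$ est irr\'eductible et unirationnel. On traite aussi les morphismes de restriction donn\'ee \`a un diviseur.

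\medskip

{\it Summary.}
Let $X\subset\P^n$ be a smooth hypersurface of degree $d$ over an algebraically closed field of characteristic zero. We give an explicit integer $N(m,d)$ such that the following statements hold as soon as $n\ge N(m,d)$.

(a) For every $e\ge 1$, the space of morphisms of degree $e$ from $\P^m$ to $X$ is irreducible and unirational. In particular, the spaces of rational curves on $X$ are unirational in all degrees.

(b) A general such morphism, kept fixed along a divisor of degree at most $e/4$, has a unirational space of deformations.

The point is that the bound does not involve $e$. The proof lowers the degree of the equations step by step, by means of polar forms taken along auxiliary maps of degree about $e/2$. Each step is a linear problem over the polynomial ring, and a bounded number of auxiliary maps is enough to solve it.

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic zero, $V$ a $k$-vector space of dimension $n+1$, and $F$ a form of degree $d\ge3$ on $V$ which defines a smooth hypersurface $X\subset\P^n$. Let $m\ge1$ and $R=k[t_0,\dots,t_m]$. Write $R_c$ for the space of forms of degree $c$ in $R$, and $P(c)=\binom{m+c}{m}$ for its dimension. If $x\in V\otimes R_e$, then $F(x)\in R_{de}$. Set
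$$Z_e=\{x\in V\otimes R_e\ :\ F(x)=0\}.$$
This cone is defined by $P(de)$ forms of degree $d$ in $(n+1)P(e)$ variables. The points $x\in Z_e$ which vanish nowhere on $\P^m$ form an open subset. Its quotient by the scalars is the space $\Mor_e(\P^m,X)$ of morphisms $f:\P^m\to X$ with $f^*\mathcal O(1)\simeq\mathcal O(e)$.

\medskip

When $n$ is large with respect to $d$, the following properties are known.

(i) The hypersurface $X$ is unirational. This is due to Morin \cite{Mo} for general $X$, and to Harris, Mazur and Pandharipande \cite{HMP} for every smooth $X$. The bounds were improved by Beheshti and Riedl \cite{BR}, and for general $X$ by Cheng \cite{Ch}.

(ii) For general $X$, the variety of lines on $X$ is unirational. So is the variety of $m$-planes, if $n$ is also large with respect to $m$ (Debarre and Manivel \cite{DM}). This is the case $e=1$.

(iii) The spaces $\Mor_e(\P^1,X)$ are irreducible and of the expected dimension for all $e$. See Harris, Roth and Starr \cite{HRS} and Riedl and Yang \cite{RY} for general $X$, and Browning and Vishe \cite{BV} for every smooth $X$.

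(iv) For general $X$, and $n$ at least of the order of $d^2$, the spaces of rational curves on $X$ are rationally connected (Harris and Starr \cite{HS}). So are the spaces of rational curves of large degree through given general points (de Jong and Starr \cite{dJS2}).

\medskip

It is natural to ask whether the spaces in (iv) are unirational, as those in (i) and (ii) are, under a condition on $n$ and $d$ alone. The unirationality of $X$ does not suffice: on a very general cubic fourfold, the spaces of rational curves of odd degree at least $5$ are not even uniruled \cite{dJS1}. One may regard $Z_e$ as a complete intersection and apply Morin's method to it. But the number of equations grows with $e$, and so does the resulting bound on $n$. Already for an intersection of $c$ quadrics the method needs a number of variables quadratic in $c$, whereas for $Z_e$ the ratio of variables to equations stays bounded.

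The same question arises for $m\ge2$. In the analogy with topology which underlies \cite{dJS2}, and which goes back to a suggestion of Mazur, property (iv) plays the role of simple connectedness, and the spaces $\Mor_e(\P^m,X)$ measure higher connectedness. For $m=2$, Browning and Yamagishi \cite{BY} have studied their irreducibility by the circle method.

To my knowledge, unirationality under a bound independent of $e$ was not known in any of these cases, even for rational curves on cubics, and for $m\ge2$ neither was rational connectedness. We prove the following two theorems. Put
$$p=(m+1)(4m+1)^m,\qquad N(m,d)=p^{\,(d+2)^{\lfloor d/2\rfloor+2}}.$$

\medskip

{\bf Theorem A} (Theorem \ref{thmA}).
{\it Let $X\subset\P^n$ be a smooth hypersurface of degree $d\ge3$, with $n\ge N(m,d)$. For every $e\ge1$, the space $\Mor_e(\P^m,X)$ is irreducible, of dimension $(n+1)P(e)-P(de)-1$, and unirational.}

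\medskip

{\bf Theorem B} (Theorem \ref{thmB}).
{\it Under the same hypotheses, let $D\subset\P^m$ be an effective divisor of degree $q\le e/4$. A general $f\in\Mor_e(\P^m,X)$ is a smooth point of the variety of morphisms of degree $e$ which agree with $f$ on $D$, and the component through $f$ is unirational.

In particular, given $q$ distinct points of $\P^1$ and $e\ge4q$, the evaluation map $\Mor_e(\P^1,X)\to X^q$ is dominant, and every component of its general fibre is unirational.}

\medskip

The integer $N(m,d)$ is very large and is certainly not optimal. Two questions remain.

(1) What is the true range of unirationality? For rational curves on cubics, is it the range in which these spaces are rationally connected?

(2) For $m\ge2$, are the spaces $\Mor_e(\P^m,X)$ rationally connected under a bound on $n$ which is polynomial in $d$?

\medskip

Here is the principle of the proof in the case of a cubic, whose trilinear form we also write $F$. Choose a subspace $M\subset V$ on which $F$ vanishes. Write $e=a+b$ with $a$ and $b$ close to $e/2$, and take $h_1,\dots,h_s\in M\otimes R_a$. The conditions $F(x,h_i,h_j)=0$ are linear in $x\in V\otimes R_e$. Once they hold, the equation
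$$F(x+r_1h_1+\dots+r_sh_s)=0$$
is of degree one in the unknowns $r_i\in R_b$. As $b$ is a fixed proportion of $e$, one can solve it with $s$ bounded independently of $e$. As $a$ is a fixed proportion of $e$, the $h_i$ move enough to reach a general point of $Z_e$, with $\dim M$ bounded independently of $e$. For $d>3$ the auxiliary conditions have degree up to $d-2$ in $x$, and one treats them in the same way.

Lowering degrees by means of polar forms along a linear space is classical, see \cite{Mo,HMP,Ch}. The comparison of the dimensions of the $R_c$ is the one behind the theorems of Tsen and Lang \cite{La}. What is new is to take the polars along maps of degree proportional to $e$.

\medskip

The paper is organized as follows.

In \S\ref{prelim} we prove two lemmas, one on the subforms of a nonsingular form and one on monomials.

In \S\ref{descent} we carry out the descent. It applies at any point where certain linear maps are surjective. We call such a point regular.

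In \S\ref{regular} we write down a form, depending only on $m$ and $d$, which has a regular point for every $e$. By \S\ref{prelim} it is a subform of $F$.

In \S\ref{irred}, which is independent of \S\S\ref{prelim}--\ref{regular}, we show that $Z_e$ is irreducible when $n\ge4(2d^2)^m$. We count points over finite fields as in \cite{BV}, and we estimate the exponential sums through their singular loci, as Sawin \cite{Sa} did for Waring's problem. For $m=1$ the main theorem of \cite{BV} would be enough for our purposes. For general $m$ I know of no reference.

In \S\ref{final} we deduce Theorems A and B.

\section{Subforms and monomials}\label{prelim}

\subsection{Subforms of a nonsingular form}

The next lemma is a case of the universality of forms of high rank (Kazhdan and Ziegler \cite{KZ}). We give a proof in order to have an explicit bound.

\begin{lemma}\label{subform}
Let $W$ be a form of degree $d$ on $k^\sigma$, and let $c=\binom{\sigma+d-1}{d}$. If $n+1\ge2c$, there is a linear map $\iota:k^\sigma\to V$ such that $F\circ\iota=W$.
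\end{lemma}

\begin{proof}
Let $E$ be the space of forms of degree $d$ on $k^\sigma$. It has dimension $c$. Consider the morphism
$$\Psi:\Hom(k^\sigma,V)\to E,\qquad \iota\mapsto F\circ\iota.$$
Let $\lambda$ be a nonzero linear form on $E$. The $d$-th powers span $E$, so there is a linear form $l$ on $k^\sigma$ with $\lambda(l^d)\ne0$. On the subspace $\{l\otimes v: v\in V\}$, the form $\lambda\circ\Psi$ equals $\lambda(l^d)F(v)$, which has no critical point other than $0$. The cone of critical points of $\lambda\circ\Psi$ therefore meets this subspace only at $0$, and has codimension at least $n+1$.

Letting $\lambda$ vary up to scalars, we see that $\Psi$ is smooth outside a closed set of codimension at least $n+1-(c-1)>c$. The cone $\Psi^{-1}(0)$ has codimension at most $c$, so it contains a point where $\Psi$ is smooth. Thus the image of $\Psi$ contains a neighbourhood of $0$. It is stable under scalars, hence equal to $E$.
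\end{proof}

\subsection{Bounded families of monomials}

\begin{lemma}\label{monomials}
Let $c_0$ and $c_1$ be natural numbers with $c_1\le4(c_0+1)$. There is a set of at most $p$ monomials of degree $c_1$ in $R$ such that every monomial of degree at least $c_0+c_1$ is divisible by one of them.
\end{lemma}

\begin{proof}
Put $\delta=\lfloor c_0/m\rfloor+1$, so that $m(\delta-1)\le c_0$ and $m\delta\ge c_0+1$. Take the monomials of degree $c_1$ in which at most one exponent is not a multiple of $\delta$. Their number is at most $(m+1)(c_1/\delta+1)^m\le p$.

Given a monomial of degree at least $c_0+c_1$, round the exponents of $t_1,\dots,t_m$ down to multiples of $\delta$. The degree remains at least $c_1$. Now lower the exponent of $t_0$ one unit at a time, then, once it is zero, that of $t_1$, and so on, until the degree is $c_1$. At every stage at most one exponent is not a multiple of $\delta$.
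\end{proof}

Until the end of \S\ref{regular} we fix integers $e\ge1$ and $q$ with $0\le q\le e/4$. We put
$$a=\lfloor e/2\rfloor,\qquad b=e-a\ge a.$$
Both $a$ and $e$ are at most $4(a-q+1)$. Lemma \ref{monomials}, applied with $c_0=a-q$, gives monomials
$$\varphi_1,\dots,\varphi_p\in R_a,\qquad \xi_1,\dots,\xi_p\in R_e,$$
where repetitions are allowed.

\begin{lemma}\label{span}
Let $I=gR$, where $g$ is a nonzero form of degree at most $q$. Let $c\ge a$ and $i,j\ge0$. Then $I_{c+ia+je}$ is the sum of the subspaces $\theta I_c$, where $\theta$ runs through the products of $i$ of the $\varphi_\nu$ and $j$ of the $\xi_\nu$.
\end{lemma}

\begin{proof}
We have $I_c=gR_{c-\deg g}$ with $c-\deg g\ge c_0$. Hence $\sum_\nu\varphi_\nu I_c=I_{c+a}$ and $\sum_\nu\xi_\nu I_c=I_{c+e}$ for all $c\ge a$. The lemma follows by induction on $i+j$.
\end{proof}

\section{Descent along polar forms}\label{descent}

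In this section $I=gR$ is the ideal of an effective divisor $D\subset\P^m$. We allow $g=1$, in which case $I=R$ and $D$ is empty. That is the only case needed for Theorem A.

\subsection{The polar equations}

Put $\ell=\lfloor d/2\rfloor$. Suppose given a subspace $M\subset V$ on which $F$ vanishes, and a finite set $S$ partitioned into blocks $S_1,\dots,S_\ell$. Introduce indeterminates $z_s$ for $s\in S$. For $x\in V\otimes R_e$ and $H=(h_s)\in(M\otimes R_a)^S$, write
\begin{equation}\label{expansion}
F\Big(x+\sum_{s\in S}z_sh_s\Big)=\sum_\alpha F_\alpha(x,H)\,\alpha,
\end{equation}
where $\alpha$ runs through the monomials in the $z_s$. Let $|\alpha|$ be the degree of $\alpha$. The coefficient $F_\alpha(x,H)$ is homogeneous of degree $d-|\alpha|$ in $x$. It lies in $R_{c(\alpha)}$, where
$$c(\alpha)=|\alpha|\,a+(d-|\alpha|)\,e.$$
We have $F_1(x,H)=F(x)$. Since $F$ vanishes on $M$, we have $F_\alpha=0$ whenever $|\alpha|\ge d$.

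Call a monomial $\alpha$ {\it admissible of level $j$}, for $0\le j\le\ell$, if the following conditions hold: $|\alpha|\le d-1$, the degree of $\alpha$ in each of the blocks $S_1,\dots,S_j$ is at least $2$, and $\alpha$ does not involve the other blocks. Let $\cA$ be the set of all admissible monomials. Let $\cL\subset\cA$ consist of those of degree $d-1$, and let $\cN_j\subset\cA$ consist of those of level $j$ and of degree at most $d-2$. We have $\cN_0=\{1\}$. The set $\cN_\ell$ is empty, because $2\ell\ge d-1$. Thus
$$\cA=\cL\sqcup\cN_0\sqcup\dots\sqcup\cN_{\ell-1}.$$
For $\alpha\in\cL$, the coefficient $F_\alpha(x,H)$ is linear in $x$.

Let $\cV\subset(V\otimes R_e)\times(M\otimes R_a)^S$ be the closed subscheme defined by $F_\alpha=0$ for all $\alpha\in\cA$. The first projection maps $\cV$ to $Z_e$. We say that a point $(x,H)\in\cV$ is {\it $I$-regular} if the following linear maps are surjective.

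\smallskip
(R1) The map
$$V\otimes I_e\to\bigoplus_{\alpha\in\cL}I_{c(\alpha)},\qquad x'\mapsto\big(F_\alpha(x',H)\big)_\alpha.$$

(R2) For each $j$ with $0\le j<\ell$, the map
$$(I_b)^{S_{j+1}}\to\bigoplus_{\alpha\in\cN_j}I_{c(\alpha)},\qquad (r_s)\mapsto\Big(\sum_{s\in S_{j+1}}r_s\,F_{\alpha z_s}(x,H)\Big)_\alpha.$$

(R3) The map
$$(M\otimes I_a)^S\to\bigoplus_{\alpha\in\cA,\ \alpha\ne1}I_{c(\alpha)}$$
given by the differentials of the $F_\alpha$ with respect to $H$ at the point $(x,H)$.

\smallskip
These are open conditions on $(x,H)$.

\subsection{The descent}

For $x^0\in Z_e$, consider the vector space
$$\cX=\{x\in V\otimes R_e\ :\ x|_D=\mu\cdot x^0|_D\ \text{ for some }\mu\in H^0(D,\mathcal O_D)\}.$$
It contains $x^0$ and $V\otimes I_e$. If $D$ is empty, it is all of $V\otimes R_e$.

\begin{prop}\label{main}
Let $\omega=(x^0,H^0)$ be an $I$-regular point of $\cV$.

(a) The scheme $Z_e\cap\cX$ is smooth at $x^0$, of codimension $\dim I_{de}$ in $\cX$. Its component through $x^0$ is unirational.

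(b) If $I=R$, the projection $\cV\to Z_e$ is smooth at $\omega$, and $x^0$ vanishes nowhere on $\P^m$.
\end{prop}

\begin{proof}
Let $\cH$ be the affine space $H^0+(M\otimes I_a)^S$. For $(x,H)\in\cX\times\cH$ and $\alpha\in\cA$ we have
$$F_\alpha(x,H)|_D=\mu^{d-|\alpha|}F_\alpha(x^0,H^0)|_D=0.$$
Hence $F_\alpha$ defines a morphism $\cX\times\cH\to I_{c(\alpha)}$. For $0\le j\le\ell$, let $Y_j\subset\cX\times\cH$ be the closed subscheme defined by
$$F_\alpha=0\qquad\text{for }\alpha\in\cL\cup\cN_j\cup\dots\cup\cN_{\ell-1}.$$
These equations include those of all admissible monomials of level at least $j$. We have
$$\omega\in Y_0\subset Y_1\subset\dots\subset Y_\ell,\qquad Y_0=\cV\cap(\cX\times\cH).$$
We show by descending induction on $j$ that {\it $Y_j$ is smooth at $\omega$, and that its component through $\omega$ is stably rational}.

\medskip

The equations of $Y_\ell$ are linear in $x$. By (R1), the linear map $\cX\to\bigoplus_{\alpha\in\cL}I_{c(\alpha)}$ which they define is surjective for $H=H^0$, hence for all $H$ in an open neighbourhood of $H^0$ in $\cH$. Over this neighbourhood $Y_\ell$ is a vector bundle. This settles the case $j=\ell$.

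\medskip

Let $j<\ell$, and assume the assertion for $Y_{j+1}$. The vector group $T=(I_b)^{S_{j+1}}$ acts on $\cX\times\cH$ by
$$r\cdot(x,H)=\Big(x+\sum_{s\in S_{j+1}}r_sh_s,\ H\Big).$$
Replace $z_s$ by $z_s+r_s$ in \eqref{expansion}, for $s\in S_{j+1}$. For $y=(x,H)$ this gives
\begin{equation}\label{translate}
F_\alpha(r\cdot y)=\sum_\beta n_{\alpha,\beta}\,\beta(r)\,F_{\alpha\beta}(y).
\end{equation}
Here $\beta$ runs through the monomials in the variables of the block $S_{j+1}$, and $n_{\alpha,\beta}$ is a product of binomial coefficients. It equals $1$ if $\beta=1$, or if $\alpha$ does not involve this block.

If $\alpha\in\cL$, only the term $\beta=1$ survives in \eqref{translate}. If $\alpha$ is admissible of level at least $j+1$, then each $\alpha\beta$ is either admissible of the same level or of degree at least $d$. It follows that the subscheme $Y_{j+1}$ is stable under $T$.

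Now let $\alpha\in\cN_j$. If $|\beta|\ge2$, then $\alpha\beta$ is either admissible of level $j+1$ or of degree at least $d$, so $F_{\alpha\beta}$ vanishes on $Y_{j+1}$. On $Y_{j+1}\times T$, formula \eqref{translate} therefore reduces to
\begin{equation}\label{affine}
F_\alpha(r\cdot y)=F_\alpha(y)+\sum_{s\in S_{j+1}}r_s\,F_{\alpha z_s}(y)\qquad(\alpha\in\cN_j).
\end{equation}

Let $Y'\subset Y_{j+1}\times T$ be the closed subscheme on which the expressions \eqref{affine} vanish. The automorphism $(y,r)\mapsto(r\cdot y,r)$ of $Y_{j+1}\times T$ fixes $(\omega,0)$ and maps $Y'$ isomorphically onto $Y_j\times T$.

On the other hand, by (R2) we can write $T=T'\oplus T''$, where the linear part of \eqref{affine} at $y=\omega$ maps $T'$ isomorphically onto $\bigoplus_{\alpha\in\cN_j}I_{c(\alpha)}$. This remains true for $y$ in an open neighbourhood $U$ of $\omega$ in $Y_{j+1}$. Over $U$ the equations of $Y'$ determine the $T'$-component of $r$, so that $Y'|_U\simeq U\times T''$.

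Thus a neighbourhood of $(\omega,0)$ in $Y_j\times T$ is isomorphic to a neighbourhood of $(\omega,0)$ in $Y_{j+1}\times T''$. This completes the induction.

\medskip

The scheme $Z_e\cap\cX$ is the zero fibre of $F:\cX\to I_{de}$. For $j=0$, the map (R2) sends $(r_s)$ to the differential of $F$ at $x^0$ evaluated on $\sum r_sh^0_s\in\cX$. This differential is therefore surjective, which proves the first assertion of (a).

The scheme $Y_0$ is cut out in $(Z_e\cap\cX)\times\cH$ by the $F_\alpha$ with $\alpha\in\cA$, $\alpha\ne1$. By (R3) and the Jacobian criterion, the projection $Y_0\to Z_e\cap\cX$ is smooth at $\omega$. The component of $Z_e\cap\cX$ through $x^0$ is thus dominated by a stably rational variety. This proves (a).

If $I=R$, then $Y_0=\cV$ and $Z_e\cap\cX=Z_e$, which gives the first assertion of (b). If $x^0$ vanished at a point of $\P^m$, so would all the $F_{z_s}(x^0,H^0)$, and the map (R2) for $j=0$ would not be onto $R_{de}$.
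\end{proof}

\section{Existence of a regular point}\label{regular}

\begin{prop}\label{exists}
Assume $n\ge N(m,d)$. One can choose $S=S_1\sqcup\dots\sqcup S_\ell$ and $M\subset V$ so that $\cV$ has a point which is $gR$-regular for every nonzero form $g$ of degree at most $q$.
\end{prop}

\begin{proof}
We build a form $W$ which has one term for each generator needed in (R1), (R2) and (R3). We then realize $W$ as a subform of $F$.

\medskip

{\it The blocks.} We use variables $w_\nu$ and $y_{s,\nu}$, for $1\le\nu\le p$ and $s\in S$. To a monomial $\pi$ in these variables we attach two things. Its {\it type} is the monomial in the $z_s$ obtained by the substitution $w_\nu\mapsto1$, $y_{s,\nu}\mapsto z_s$. Its {\it value} $\bar\pi\in R$ is obtained by the substitution $w_\nu\mapsto\xi_\nu$, $y_{s,\nu}\mapsto\varphi_\nu$.

For a monomial $\alpha$ in the $z_s$ with $|\alpha|\le d-1$, let $\Pi(\alpha)$ be the set of monomials $\pi$ of degree $d-1$ and of type $\alpha$. The values $\bar\pi$, for $\pi\in\Pi(\alpha)$, are all the products of $|\alpha|$ of the $\varphi_\nu$ and $d-1-|\alpha|$ of the $\xi_\nu$.

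The set $\cN_j$, and the sets $\Pi(\alpha)$ for $\alpha\in\cN_j$, depend only on $S_1,\dots,S_j$. We may therefore define the blocks recursively by
$$S_{j+1}=\{(\alpha,\pi,\nu)\ :\ \alpha\in\cN_j,\ \pi\in\Pi(\alpha),\ 1\le\nu\le p\}\qquad(0\le j<\ell).$$

\medskip

{\it The form.} For each $\alpha\in\cA$ with $\alpha\ne1$, choose $s(\alpha)\in S$ such that $z_{s(\alpha)}$ divides $\alpha$, and put $\alpha^-=\alpha/z_{s(\alpha)}$. With further variables $u_{\alpha,\pi}$ and $v_{\alpha,\pi}$, set
$$W=\sum_{s=(\alpha,\pi,\nu)\in S}y_{s,\nu}\,\pi\ +\ \sum_{\alpha\in\cL}\ \sum_{\pi\in\Pi(\alpha)}u_{\alpha,\pi}\,\pi\ +\ \sum_{\substack{\alpha\in\cA\\ \alpha\ne1}}\ \sum_{\pi\in\Pi(\alpha^-)}v_{\alpha,\pi}\,\pi.$$
This is a form of degree $d$ which depends only on $m$ and $d$.

Let us bound the number $\sigma$ of its variables. Put $n_j=p\,(1+|S_1|+\dots+|S_j|)$, so that $n_0=p$. A monomial determines its type, hence $|S_{j+1}|\le p\,n_j^{d-1}$ and
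$$n_{j+1}\le n_j+p^2n_j^{d-1}\le n_j^{d+2}.$$
There are at most $n_\ell^{d-1}$ variables $u_{\alpha,\pi}$. There are at most $n_\ell^{d}$ variables $v_{\alpha,\pi}$, since $s(\alpha)$ and $\pi$ together determine $\alpha$. Thus $\sigma\le n_\ell^{d+2}$, and
$$2\binom{\sigma+d-1}{d}\le\sigma^{d+2}\le p^{(d+2)^{\ell+2}}=N(m,d).$$
By Lemma \ref{subform}, there is a linear map $\iota:k^\sigma\to V$ with $F\circ\iota=W$. We write $[w_\nu]$, $[y_{s,\nu]}$, $[u_{\alpha,\pi}]$, $[v_{\alpha,\pi}]$ for the images in $V$ of the basis vectors of $k^\sigma$.

Let $M\subset V$ be the span of the $[y_{s,\nu}]$ and the $[v_{\alpha,\pi}]$. In the first and third sums defining $W$, the type of $\pi$ has degree at most $d-2$, so $\pi$ is divisible by some $w_\nu$. Every term of $W$ thus contains a variable $w_\nu$ or $u_{\alpha,\pi}$, and $F$ vanishes on $M$.

\medskip

{\it The point.} Put
$$x^0=\sum_\nu[w_\nu]\otimes\xi_\nu\in V\otimes R_e,\qquad h^0_s=\sum_\nu[y_{s,\nu}]\otimes\varphi_\nu\in M\otimes R_a.$$
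Then
\begin{equation}\label{special}
F\Big(x^0+\sum_sz_sh^0_s\Big)=\sum_{s=(\alpha,\pi,\nu)\in S}\varphi_\nu\,\bar\pi\ \alpha z_s.
\end{equation}
Each monomial $\alpha z_s$ on the right has degree one in the last block which it involves, and $z_s$ is its variable in that block. These monomials are therefore pairwise distinct, and none is admissible. So $\omega=(x^0,H^0)$ lies in $\cV$. Let $I=gR$ with $\deg g\le q$. We check that $\omega$ is $I$-regular.

\medskip

{\it Condition} (R1). Let $\alpha\in\cL$, $\pi\in\Pi(\alpha)$, $r\in I_e$, and $x'=[u_{\alpha,\pi}]\otimes r$. The monomial $\pi$ involves no $w_\nu$, and
$$F\Big(x'+\sum_sz_sh_s^0\Big)=r\,\bar\pi\ \alpha.$$
So the image of $x'$ is $r\bar\pi$ in the summand of index $\alpha$, and zero in the other summands. By Lemma \ref{span}, these elements span $I_{e+(d-1)a}=I_{c(\alpha)}$.

\medskip

{\it Condition} (R2). Let $s=(\alpha,\pi,\nu)\in S_{j+1}$. By \eqref{special}, the coordinate $r_s\in I_b$ contributes $r_s\varphi_\nu\bar\pi$ to the summand of index $\alpha$, and zero to the other summands. For fixed $\alpha$, the $\varphi_\nu\bar\pi$ are all the products of $|\alpha|+1$ of the $\varphi$'s and $d-1-|\alpha|$ of the $\xi$'s. We have
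$$b+(|\alpha|+1)\,a+(d-1-|\alpha|)\,e=c(\alpha),$$
and Lemma \ref{span} gives the surjectivity.

\medskip

{\it Condition} (R3). Let $\alpha\in\cA$ with $\alpha\ne1$, let $\pi\in\Pi(\alpha^-)$, and let $r\in I_a$. If we add $[v_{\alpha,\pi}]\otimes r$ to $h^0_{s(\alpha)}$, the left side of \eqref{special} changes by exactly
$$r\,z_{s(\alpha)}\cdot\bar\pi\,\alpha^-=r\,\bar\pi\ \alpha.$$
The image of the differential therefore contains the element which is $r\bar\pi$ in the summand of index $\alpha$ and zero elsewhere. We have
$$a+(|\alpha|-1)\,a+(d-|\alpha|)\,e=c(\alpha),$$
and Lemma \ref{span} applies once more.
\end{proof}

\section{Irreducibility}\label{irred}

For a linear form $\lambda$ on $R_{de}$, let $\rho(\lambda)$ be the rank of the pairing
$$R_e\times R_{(d-1)e}\to k,\qquad(f,f')\mapsto\lambda(ff').$$
It is zero only for $\lambda=0$. Let $G_\lambda$ be the form $x\mapsto\lambda(F(x))$ on $V\otimes R_e$.

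\subsection{Two dimension estimates}

\begin{lemma}\label{critical}
The cone of critical points of $G_\lambda$ has codimension at least $(n+1)\rho(\lambda)/(d-1)^m$ in $V\otimes R_e$.
\end{lemma}

\begin{proof}
Put $\rho=\rho(\lambda)$, and let $\partial_0F,\dots,\partial_nF$ be the partial derivatives of $F$. For a subspace $J\subset R_{(d-1)e}$ of codimension $\rho$, consider the cone
$$\Sigma_J=\{x\in V\otimes R_e\ :\ \partial_iF(x)\in J\text{ for all }i\}.$$
The critical locus of $G_\lambda$ is $\Sigma_J$, with $J$ the right kernel of the pairing. We prove the bound for every $J$.

On the Grassmannian, the function $J\mapsto\dim\Sigma_J$ is upper semicontinuous and invariant under $\mathrm{GL}_{m+1}$. By Borel's fixed point theorem it attains its maximum at a point fixed by a given Borel subgroup. We may thus assume that $J$ is spanned by monomials and is stable under the derivations $t_i\,\partial/\partial t_0$ for $i\ge1$.

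Set $t_0=1$, so that $R_c$ becomes the space of polynomials of degree at most $c$ in $t_1,\dots,t_m$. Let $O\subset\N^m$ be the set of $\gamma$ with $|\gamma|\le(d-1)e$ and $t^\gamma\notin J$. It has $\rho$ elements. If $t^\gamma\in J$ and $|\gamma|<(d-1)e$, then $t_it^\gamma\in J$, since the characteristic is zero. So $O$ is stable under lowering coordinates. Let
$$O'=\{\beta\in\N^m:(d-1)\beta\in O\}.$$
Dividing by $d-1$ and rounding down maps $O$ to $O'$, with fibres of at most $(d-1)^m$ elements. Hence $|O'|\ge\rho/(d-1)^m$.

Every $\beta\in O'$ satisfies $|\beta|\le e$. Let $x=\sum_{\beta\in O'}x_\beta t^\beta$ be a nonzero element of $V\otimes R_e$, and let $\beta$ be the smallest exponent in the lexicographic order with $x_\beta\ne0$. The coefficient of $t^{(d-1)\beta}$ in $\partial_iF(x)$ is $\partial_iF(x_\beta)$. It is nonzero for some $i$, because $X$ is smooth. Hence $x\notin\Sigma_J$. The cone $\Sigma_J$ thus meets a subspace of dimension $(n+1)|O'|$ only at the origin, which gives the bound.
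\end{proof}

\begin{lemma}\label{rank}
The locally closed set $\Lambda_\rho=\{\lambda:\rho(\lambda)=\rho\}$ has dimension at most $2(2d)^m\rho$.
\end{lemma}

\begin{proof}
Let $\lambda\in\Lambda_\rho$, and let $U\subset R_e$ and $J\subset R_{(d-1)e}$ be the two kernels of the pairing. Both have codimension $\rho$. At a bilinear form of rank $\rho$, the tangent space to the variety of forms of rank $\rho$ consists of the forms which vanish on the product of the two kernels. So every tangent vector to $\Lambda_\rho$ at $\lambda$ vanishes on the subspace $UJ\subset R_{de}$ spanned by the products. It suffices to bound the codimension of $UJ$.

Fix a monomial order. Let $B\subset\N^{m+1}$ be the set of exponents of degree $e$ which are not leading exponents of elements of $U$. Define $B'$ in the same way for $J$, in degree $(d-1)e$. Each of these sets has $\rho$ elements.

For each $\gamma\in\N^{m+1}$ of degree $de$, round the coordinates of $\gamma/d$ up or down so as to obtain $\beta(\gamma)\in\N^{m+1}$ of degree $e$ with $|\beta(\gamma)_i-\gamma_i/d|<1$ for all $i$. Put $\beta'(\gamma)=\gamma-\beta(\gamma)\in\N^{m+1}$. Given either $\beta(\gamma)$ or $\beta'(\gamma)$, each $\gamma_i$ lies in an open interval of length at most $2d$. As $\gamma$ is determined by $m$ of its coordinates, the fibres of $\beta$ and of $\beta'$ have at most $(2d)^m$ elements.

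If $\beta(\gamma)\notin B$ and $\beta'(\gamma)\notin B'$, then $\gamma$ is the leading exponent of an element of $UJ$. The codimension of $UJ$ is therefore at most $2(2d)^m\rho$.
\end{proof}

\subsection{Counting points}

We use the following case of a theorem of Katz \cite{Ka}. Let $G$ be a nonzero form of degree $d$ in $K$ variables over a finite field $\mathbb F_Q$ of characteristic prime to $d$. Let $\delta$ be the dimension of its affine cone of critical points, and let $\psi$ be a nontrivial additive character of $\mathbb F_Q$. Then
\begin{equation}\label{katz}
\Big|\sum_{x\in\mathbb F_Q^K}\psi(G(x))\Big|\le C\,Q^{(K+\delta)/2},
\end{equation}
where $C$ depends only on $K$ and $d$.

\begin{thm}\label{irreducible}
Assume $n\ge4(2d^2)^m$. For every $e\ge1$, the cone $Z_e$ is irreducible, of dimension $(n+1)P(e)-P(de)$.
\end{thm}

\begin{proof}
Fix $e$, and put $K=(n+1)P(e)$. Choose a finitely generated subring $A\subset k$ which contains $1/d$ and the coefficients of $F$. By constructibility, after inverting a nonzero element of $A$, we may assume that over every geometric point of $\operatorname{Spec}A$ the conclusions of Lemmas \ref{critical} and \ref{rank} hold, and that $Z_e$ has the same dimension and the same number of irreducible components as over $k$. Reduce modulo a maximal ideal of $A$, and let $\mathbb F_Q$ run through the finite extensions of the residue field.

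Orthogonality of characters gives
$$Q^{P(de)}\,\#Z_e(\mathbb F_Q)=\sum_\lambda\ \sum_{x\in\mathbb F_Q^K}\psi(G_\lambda(x)),$$
where $\lambda$ runs through the linear forms on $R_{de}$ defined over $\mathbb F_Q$. The term $\lambda=0$ equals $Q^K$. Let $\rho\ge1$. For $\lambda\in\Lambda_\rho$ the form $G_\lambda$ is nonzero, by Lemma \ref{critical}. By the two lemmas and \eqref{katz}, the terms with $\rho(\lambda)=\rho$ contribute $O(Q^{K-\epsilon\rho})$, where
$$\epsilon=\frac{n+1}{2(d-1)^m}-2(2d)^m>0$$
and the implied constant does not depend on $Q$. Hence
$$\#Z_e(\mathbb F_Q)=Q^{K-P(de)}\big(1+O(Q^{-\epsilon})\big).$$
By the Lang--Weil estimate, $Z_e$ has dimension $K-P(de)$, and exactly one geometric component of this dimension. Since $Z_e$ is defined by $P(de)$ equations in $K$ variables, it has no component of smaller dimension.
\end{proof}

\section{Hypersurfaces of small degree}\label{final}

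We have $p\ge2\cdot5^m$, hence $N(m,d)\ge4(2d^2)^m$. Theorem \ref{irreducible} therefore applies whenever $n\ge N(m,d)$.

\begin{thm}\label{thmA}
Let $k$ be an algebraically closed field of characteristic zero, and let $X\subset\P^n$ be a smooth hypersurface of degree $d\ge3$ over $k$. Assume $n\ge N(m,d)$. For every $e\ge1$, the space $\Mor_e(\P^m,X)$ is irreducible, of dimension $(n+1)P(e)-P(de)-1$, and unirational.
\end{thm}

\begin{proof}
Proposition \ref{exists}, with $q=0$, provides an $R$-regular point $(x^0,H^0)$. By Proposition \ref{main}, the cone $Z_e$ is smooth at $x^0$, its component through $x^0$ is unirational, and $x^0$ defines a morphism $\P^m\to X$. By Theorem \ref{irreducible}, this component is the whole of $Z_e$, and it has dimension $(n+1)P(e)-P(de)$. The space $\Mor_e(\P^m,X)$ is the quotient by the scalars of a nonempty open subset of $Z_e$.
\end{proof}

\begin{thm}\label{thmB}
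Keep the hypotheses of Theorem \ref{thmA}. Let $D\subset\P^m$ be an effective divisor of degree $q\le e/4$.

(a) There is a dense open subset $U\subset\Mor_e(\P^m,X)$ with the following property. Every $f\in U$ is a smooth point of the variety of morphisms $f'$ of degree $e$ with $f'|_D=f|_D$, and the component through $f$ is unirational.

(b) Suppose that $m=1$ and that $D$ consists of $q$ distinct points. The evaluation map $\Mor_e(\P^1,X)\to X^q$ at these points is dominant, and every irreducible component of its general fibre is unirational.
\end{thm}

\begin{proof}
Let $I$ be the ideal of $D$. The points of $\cV$ which are both $R$-regular and $I$-regular form an open set, which is nonempty by Proposition \ref{exists}. By Proposition \ref{main}(b), its image in $Z_e$ is open and consists of points which vanish nowhere on $\P^m$. Let $U$ be the corresponding open subset of $\Mor_e(\P^m,X)$. It is dense, by Theorem \ref{thmA}.

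Let $f\in U$. It is represented by a point $x^0\in Z_e$ which lifts to an $I$-regular point of $\cV$. A morphism represented by $x$ agrees with $f$ on $D$ if and only if $x|_D$ is a multiple of $x^0|_D$ by a function on $D$, which is then a unit. These morphisms therefore form the quotient by the scalars of an open neighbourhood of $x^0$ in $Z_e\cap\cX$. So (a) follows from Proposition \ref{main}(a).

In case (b) we have $\dim\cX=(n+1)(e+1-q)+q$ and $\dim I_{de}=de+1-q$. By Proposition \ref{main}(a), the fibre of the evaluation map through $f\in U$ has codimension $q(n-1)=\dim X^q$ at $f$. The map is therefore dominant. For reasons of dimension, no component of a general fibre is contained in the complement of $U$. We conclude by (a).
\end{proof}

\begin{rmk}
For $m=1$, the moduli space of maps of degree $e$ from a smooth rational curve with $q$ marked points to $X$ is dominated by an open subset of $\Mor_e(\P^1,X)\times(\P^1)^q$. When $n\ge N(1,d)$, it is thus unirational for all $e\ge1$ and all $q\ge0$.
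\end{rmk}

\begin{rmk}
The form $W$ and the linear map $\iota$ of \S\ref{regular} do not depend on $e$. If $F$ and $\iota$ are defined over a subfield $k_0\subset k$, then so are the point $\omega$ and, for $I=R$, all the steps of \S\ref{descent}. The spaces $\Mor_e(\P^m,X)$ are then all unirational over $k_0$. For instance, if $X$ is defined over a number field and $n\ge N(m,d)$, there is a single finite extension of that field over which the morphisms $\P^m\to X$ are Zariski dense in every degree.
\end{rmk}

\end{document}
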